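\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\uhp{\mathfrak H}
\newcommand\Gm{\Gamma}
\newcommand\tG{\tilde G}
\newcommand\tGm{\tilde\Gamma}
\newcommand\W{\mathcal W}
\newcommand\C{\mathcal C}
\newcommand\ld{\lambda}
\newcommand\kp{\kappa}
\newcommand\vt{\vartheta}
\newcommand\ph{\varphi}

\begin{document}
\title{Maass cusp forms do not survive a variation of the weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
No Maass cusp form for the modular group has cuspidal perturbations
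of all orders, and no cuspidal eigenvalue is the limit of an analytic
eigenvalue curve of varying weight. The method applies to a class of
groups containing the Hecke triangle groups.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the fate of a Maass cusp form of weight
zero when the weight becomes a small real number. We prove that, for
the modular group and many other groups, every such form is destroyed.

Two problems lead to this question. The first comes from the theory
of higher order forms. Bruggeman and Diamantis \cite{BD} showed that
a Maass form has perturbations of every order on the universal
covering group, provided that exponential growth at the cusps is
allowed. Spectral theory is concerned with forms that decay, and one
would like to know what remains of their theorem for these. For the
modular group the weight is the only direction in which a form can be
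perturbed. We show that the situation for cusp forms is the opposite
of that in \cite{BD}: for a given eigenvalue, the rapidly decreasing
forms of \emph{all} orders together span a space of finite dimension.

The second problem goes back to Bruggeman's study \cite{Br86,Br94} of
the multiplier systems of the real powers of the eta function. In
small non-zero weight the spectrum is discrete, and the eigenvalues
lie on analytic curves. As the weight tends to zero the curves crowd
together and form the continuous spectrum. Does any of them converge
to the eigenvalue of a cusp form? Str\"omberg \cite{St} studied this
limit numerically. We prove that the answer is negative. In any
bounded range of eigenvalues above $1/4$, all crossings of the curves
are avoided once the weight is small enough.

The usual way to show that a cusp form dissolves is the criterion of
Phillips and Sarnak \cite{PS85,PS94}, which requires a certain
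integral to be non-zero. Luo \cite{Luo} established this for a
positive proportion of forms in the case of Teichm\"uller
deformations, and Petridis and Risager \cite{PR} gave criteria of
higher order. For the variation of the weight, the first integral
vanishes by symmetry for every even form on the modular group. Our
proof evaluates no such integral, and it assumes nothing about
multiplicities of eigenvalues.

The argument is global in the weight. The Fourier terms of a form
with parameter $r$ have orders $n+r$, $n\in\ZZ$. If a cusp form
survives near $r=0$, the term of order $r$ vanishes along the whole
family. We follow the family to $r=1$, where the term of order $r-1$
degenerates. The term that is already absent makes the eigenvalue
problem overdetermined. This forces the eigenvalue to have a
convergent Puiseux expansion at $r=1$. On the other hand, the decay
of the degenerating term is a transcendental condition, involving
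$|r-1|^{\sqrt{1-4\ld}}$. The two facts are compatible only if this
term vanishes as well. The family therefore passes $r=1$, and it loses
one more Fourier term at each integer, until nothing is left.

Several ingredients are known. Truncation of Fourier terms is due to
Lax and Phillips and to Colin de Verdi\`ere \cite{CdV}, and it is the
main tool of \cite{Br94}. The factor $|r|^{\sqrt{1-4\ld}}$ at a closing
cusp appears in \cite{Br86,Se,BFM}. Following a branch of cusp forms
into a degenerate limit is the strategy of Wolpert \cite{Wo}, Judge
\cite{Ju}, and Hillairet and Judge \cite{HJ}. What we add is the
propagation of vanishing from one integer to the next.

The same mechanism removes the embedded eigenvalues for all but
countably many members of certain families in which some cusps stay
open. It has limitations. It needs a condition on the cusps, and it
gives no effective bound for the order at which a cusp form is
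obstructed. It also does not decide whether Weyl's law holds for any
individual non-congruence group.

\section{Structure of the paper}

In \S\ref{sect-forms} we introduce the families and state the results,
Theorems \ref{thm-pert}, \ref{thm-curves} and \ref{thm-open}.
Section \ref{sect-trunc} describes forms for which finitely many
Fourier terms vanish. The main step, the passage through an integer,
is carried out in \S\ref{sect-pass}. The theorems are deduced in
\S\ref{sect-proofs}.

\section{Automorphic forms of varying weight}\label{sect-forms}

\subsection{Characters on the universal covering group}
We use the coordinates $(z,\vt)\in\uhp\times\RR$ of \cite[\S5]{BD} on
the universal covering group $\tG$ of $\mathrm{PSL}_2(\RR)$. The
Casimir operator is
$\omega=-y^2\partial_y^2-y^2\partial_x^2+y\partial_x\partial_\vt$.

Let $\Gm\subset\mathrm{PSL}_2(\RR)$ be a cofinite discrete group with
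cusps, let $X=\Gm\backslash\uhp$, and let $\C$ be a set of
representatives of the cusps. For $\kp\in\C$ choose $g_\kp$ with
$g_\kp\infty=\kp$ such that $g_\kp^{-1}\Gm_\kp g_\kp$ is generated by
$z\mapsto z+1$. The preimage $\tGm\subset\tG$ has parabolic generators
$\pi_\kp$, elliptic generators $\varepsilon_1,\dots,\varepsilon_l$,
hyperbolic generators $\eta_1,\dots,\eta_{2g}$, and the central
generator $\zeta:(z,\vt)\mapsto(z,\vt+\pi)$. The relations are
\begin{equation}\label{rel}
\varepsilon_j^{v_j}=\zeta,\qquad
\prod_\kp\pi_\kp\prod_j\varepsilon_j\prod_j[\eta_{2j-1},\eta_{2j}]
=\zeta^{2g-2+|\C|+l};
\end{equation}
see \cite[\S3.3]{Br94}.

Fix a non-empty set $S\subset\C$ of \emph{moving cusps}. Put
$w_\kp=1$ for $\kp\in S$ and $w_\kp=0$ otherwise. By \eqref{rel} there
is $\alpha\in\hom(\tGm,\RR)$ with
\[
\alpha(\pi_\kp)=2\pi w_\kp,\qquad \alpha(\zeta)=\pi k,\qquad
k=4\pi|S|/\mathrm{vol}(X).
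\]
We fix any such $\alpha$. An \emph{automorphic form with parameter
$r\in\RR$} and eigenvalue $\ld$ is a smooth function $F$ on $\tG$ with
\begin{equation}\label{aut}
F(\gamma g)=e^{ir\alpha(\gamma)}F(g)\quad(\gamma\in\tGm),\qquad
\partial_\vt F=ikrF,\qquad \omega F=\ld F.
\end{equation}
For the modular group $k=12$, and these are the forms with the weight
and multiplier system of $\eta^{24r}$.

\subsection{A condition on the cusps}
Let $c(\kp,\kp')$ be the smallest non-zero absolute value of a lower
left entry in $g_\kp^{-1}\Gm g_{\kp'}$.

\begin{defn}
The group $\Gm$ has \emph{unique nearest cusps} if there is a
permutation $\kp\mapsto\kp^*$ of $\C$ such that, for every $\kp$,
\begin{enumerate}
\item[a)] $c(\kp,\kp^*)<c(\kp,\kp')$ for all $\kp'\ne\kp^*$;
\item[b)] the value $c(\kp,\kp^*)$ is attained by exactly one double
coset in $\Gm_\kp\backslash\Gm/\Gm_{\kp^*}$.
\end{enumerate}
\end{defn}

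\noindent\emph{Examples.} 1. The Hecke triangle group generated by
$z\mapsto-1/z$ and $z\mapsto z+2\cos(\pi/v)$, $v\geq3$, has one cusp.
Its standard fundamental domain shows that the isometric circles of
maximal radius are the translates of the unit circle. So it has unique
nearest cusps. The case $v=3$ is the modular group.

2. Let $\Gm=\Gm_0(N)$ with $N$ squarefree, and take the Atkin--Lehner
matrices as the $g_\kp$. The sets $g_\kp^{-1}\Gm g_{\kp'}$ are the
Atkin--Lehner cosets, indexed by the divisors $d$ of $N$. Their lower
left entries lie in $(N/\sqrt d)\ZZ$. The smallest value $\sqrt N$
occurs only for $d=N$, and only in the double coset of the Fricke
involution. So $\Gm_0(N)$ has unique nearest cusps.

\subsection{Cuspidal perturbations}
We call a function $F$ on $\tG$ \emph{rapidly decreasing} if
$F(\tilde g_\kp(z,\vt))=O(y^{-A})$ as $y\to\infty$, for all $A$ and all
cusps $\kp$, uniformly for $x$ and $\vt$ in compact sets.

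\begin{defn}
Let $F_0$ be a Maass cusp form of weight zero with eigenvalue $\ld_0$.
A \emph{cuspidal perturbation of length $\ell$} of $F_0$ consists of
smooth rapidly decreasing functions $F_1,\dots,F_\ell$ and numbers
$\ld_1,\dots,\ld_\ell\in\CC$ such that $F=\sum F_jr^j$ and
$\ld=\sum\ld_jr^j$ satisfy \eqref{aut} modulo $r^{\ell+1}$.
\end{defn}

Each $F_j$ is then an invariant of order $j+1$ and generalised weight
zero in the sense of \cite{BD}. We allow the eigenvalue to move, which
makes the following statement stronger.

\begin{thm}\label{thm-pert}
Let $\Gm$ have unique nearest cusps, and let $S=\C$. For each
$\ld_0\geq1/4$ there is an $\ell$ such that no non-zero cusp form with
eigenvalue $\ld_0$ has a cuspidal perturbation of length $\ell$.
\end{thm}

All cuspidal eigenvalues of the modular group exceed $1/4$, so for
this group the theorem covers every cusp form.

\begin{cor}\label{cor-fin}
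Let $\Gm$ be a Hecke triangle group and let $\ld\geq1/4$. Consider the
smooth rapidly decreasing functions $F$ on $\tG$ that satisfy
$\omega F=\ld F$, are annihilated by a power of $\partial_\vt$, and are
annihilated by a power of the augmentation ideal of $\CC[\tGm]$. They
form a space of finite dimension.
\end{cor}

\begin{rmk}
Some condition on $\Gm$ is necessary. Twist the family for the modular
group by a non-trivial character of $\mathrm{PSL}_2(\ZZ)$. Then no
Fourier term has order zero for $r$ near $0$, so every eigenvalue
continues analytically. The eigenfunctions are families of cusp forms
for the commutator subgroup.
\end{rmk}

\subsection{Eigenvalue curves}
If $S=\C$ and $0<r<1$, the spectrum is discrete. It is described by
real-analytic functions on $(0,1)$, which we call \emph{eigenvalue
curves}.

\begin{thm}\label{thm-curves}
Let $\Gm$ have one cusp and unique nearest cusps.
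\begin{enumerate}
\item[i)] For each $\Lambda$ there is an $r_0>0$ such that all
eigenvalues in $[1/4,\Lambda]$ are simple for $0<r<r_0$.
\item[ii)] Every eigenvalue curve $\mu$ satisfies
$\limsup_{r\downarrow0}\mu(r)\leq1/4$.
\end{enumerate}
\end{thm}

If $S\neq\C$ there are Eisenstein series for every $r$, and the
continuous spectrum is $[1/4,\infty)$. The proof gives the following
by-product.

\begin{thm}\label{thm-open}
Let $\Gm$ have unique nearest cusps, and suppose that $\kp^*\notin S$
for all $\kp\in S$. For all $r$ outside a countable set there is no
non-zero square integrable automorphic form with parameter $r$ and
eigenvalue $\ld\geq1/4$.
\end{thm}

This applies to $\Gm_0(N)$, $N$ prime, with the multiplier systems of
the real powers of $\eta(z)^N/\eta(Nz)$.

\section{Fourier terms and truncation}\label{sect-trunc}

\subsection{Reduction to functions on $X$}
Fix $Y$ so large that the regions $y\geq Y-1$ at the cusps embed
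disjointly in $X$. There is a smooth real function $\theta$ on $\tG$
with
\[
\theta(\gamma g)=\theta(g)+\alpha(\gamma),\qquad
\partial_\vt\theta=k,\qquad
\theta(\tilde g_\kp(z,\vt))=2\pi w_\kp x+k\vt\quad(y\geq Y-1).
\]
Indeed, such functions exist locally over $X$. The conditions are
affine, so the local functions can be glued with a partition of unity.

The form $d\vt+dx/(2y)$ is left invariant. Hence
$A=d\theta-k\bigl(d\vt+dx/(2y)\bigr)$ descends to a real $1$-form on
$X$. The substitution $F=e^{ir\theta}f$ turns \eqref{aut} into an
equation $H_rf=\ld f$ for a function $f$ on $X$. Here $H_r$ is the
differential operator belonging to the sesquilinear form
\[
Q_r(f,g)=\int_X\Bigl((df+irAf)\cdot(d\bar g-irA\bar g)
-\frac{k^2r^2}4f\bar g\Bigr)\frac{dx\,dy}{y^2}.
\]
This form is polynomial in $r$. For real $r$ it is Hermitian and
bounded below by $-k^2r^2/4$. Since $F$ is real-analytic, a solution
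$f$ that vanishes on an open set is zero.

A \emph{mode} is a pair $(\kp,n)\in\C\times\ZZ$, and its \emph{order}
at $r$ is $\nu=n+w_\kp r$. For $y\geq Y-1$ we write
$f(g_\kp z)=\sum_nf_{\kp,n}(y)e^{2\pi inx}$. The terms of a solution
satisfy
\begin{equation}\label{ode}
-y^2\ph''+U\ph=\ld\ph,\qquad U=4\pi^2\nu^2y^2-2\pi kr\nu y.
\end{equation}
For real $\nu\neq0$, the solutions that are square integrable at
$\infty$ are the multiples of the Whittaker function
\begin{equation}\label{whit}
W_{p,\sigma}(4\pi|\nu|y),\qquad p=\tfrac12kr\,\mathrm{sign}\,\nu,\qquad
\sigma^2=\tfrac14-\ld.
\end{equation}

\subsection{Truncation}
Let $T$ be a finite set of modes. The \emph{truncation} of a function
is obtained by replacing its terms in $T$ by zero for $y>Y$. Let
$\W_T$ be the Hilbert space of those truncations of locally $H^1$
functions for which
\[
\|f\|_T^2=\int\bigl(|df|^2+y_X^2|f|^2\bigr)\frac{dx\,dy}{y^2}<\infty.
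\]
The integral is over $X$ without the horocycles $y=Y$, and $y_X$
equals $y$ above these horocycles and $1$ elsewhere. We define $Q_r$
on $\W_T$ by integration over the same set. It is a bounded form, and
the inclusion $\W_T\subset L^2(X)$ is compact. For $\iota\in T$ let
$a_\iota(f)$ be the limit of $f_\iota(y)$ as $y\uparrow Y$. Let
$\W_T^0$ be the common kernel of the $a_\iota$. We write $\|\cdot\|$
and $\langle\cdot,\cdot\rangle$ for the norm and inner product of
$L^2(X)$.

\begin{lem}\label{lem-green}
Let $r_0\in\RR$, and suppose that $T$ contains all modes of order zero
at $r_0$.
\begin{enumerate}
\item[i)] There are $c,C>0$ such that
$\mathrm{Re}\,Q_r(f,f)\geq c\|f\|_T^2-C\|f\|^2$ for all $f\in\W_T$ and
all complex $r$ near $r_0$.
\item[ii)] An element $f\in\W_T$ satisfies
$Q_r(f,g)=\ld\langle f,g\rangle$ for all $g\in\W_T^0$ if and only if
it is the truncation of a smooth solution of $H_rf=\ld f$. The
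solution is then unique. With $b_\iota(f)=f_\iota'(Y)$ we have
\begin{equation}\label{green}
Q_r(f,g)-\ld\langle f,g\rangle
=\sum_{\iota\in T}b_\iota(f)\,\overline{a_\iota(g)}
\qquad(g\in\W_T).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
At $r_0$ the modes outside $T$ satisfy $|\nu|\gg1+|n|$. For these
modes $U\geq c(1+n^2)y^2-C$. This gives i) at $r_0$, and the inequality
persists because $Q_r$ is norm continuous in $r$.

In ii), the weak equation gives $H_rf=\ld f$ below the horocycles. It
gives \eqref{ode} on $(Y-1,\infty)$ for the modes outside $T$, and on
$(Y-1,Y)$ for the modes in $T$. The latter terms have unique
extensions as solutions of \eqref{ode}. Integration by parts gives
\eqref{green} and the converse.
\end{proof}

\subsection{Branches}
For a finite set $\Sigma$ of modes, let $E_\Sigma(r,\ld)$ be the space
of square integrable solutions of $H_rf=\ld f$ whose terms in $\Sigma$
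vanish identically. A \emph{$\Sigma$-branch} on an interval is a
real-analytic function $\mu$ such that $E_\Sigma(r,\mu(r))\ne0$ for
all $r$ in the interval. For a bounded open interval $J$, let
$\Sigma(J)$ be the finite set of modes whose order vanishes somewhere
on $J$.

\begin{lem}\label{lem-cont}
Let $\Sigma=\Sigma(J)$. There are real-analytic functions
$\mu_1,\mu_2,\dots$ on $J$ with the following properties.
\begin{enumerate}
\item[i)] Only finitely many of their graphs meet a given compact
subset of $J\times\RR$.
\item[ii)] For $r\in J$, the space $E_\Sigma(r,\ld)$ has finite
dimension. It is zero unless $\ld=\mu_i(r)$ for some $i$.
\item[iii)] For each $i$, the set of $r$ with
$E_\Sigma(r,\mu_i(r))\neq0$ is either all of $J$ or has no limit point
in $J$.
\end{enumerate}
In particular, a $\Sigma$-branch on a subinterval of $J$ extends to a
$\Sigma$-branch on $J$.
\end{lem}

\begin{proof}
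By Lemma~\ref{lem-green}~i), the forms $Q_r$ on $\W_\Sigma^0$ define a
self-adjoint holomorphic family of type (B), with compact resolvent,
in the closure of $\W_\Sigma^0$ in $L^2(X)$. Such a family has a
complete orthonormal system of eigenfunctions $\psi_i(r)$ which,
together with their eigenvalues $\mu_i(r)$, are real-analytic on all
of $J$. This is \cite[Ch.~VII, Theorem 3.9 and Remark 4.22]{Ka}.
Property i) follows from the continuity of finite systems of
eigenvalues. Applying the resolvent shows that $\psi_i(r)$ is also
analytic with values in $\W_\Sigma^0$.

The elements of $E_\Sigma(r,\ld)$ have no term of order zero, so they
decay exponentially with their derivatives. By
Lemma~\ref{lem-green}~ii), they are exactly the eigenfunctions of this
family for which all $b_\iota$, $\iota\in\Sigma$, vanish. This gives
ii).

Fix $\mu=\mu_i$ and consider the finite matrix
\begin{equation}\label{Bmu}
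B_\mu(r)=\bigl(b_\iota(\psi_j(r))\bigr),\qquad
\iota\in\Sigma,\quad \mu_j\equiv\mu.
\end{equation}
It is real-analytic by \eqref{green}. If it has a non-zero kernel at
$r$, then $E_\Sigma(r,\mu(r))\ne0$. The converse holds except at the
points where $\mu$ meets a different function $\mu_j$. By i), these
points have no limit point in $J$. Now iii) follows by considering the
minors of $B_\mu$. Finally, a branch on a subinterval agrees with one
of the $\mu_i$ on an uncountable set, hence throughout the subinterval.
\end{proof}

\section{Passing an integer}\label{sect-pass}

In this section $J$ is a bounded open interval with integral end
points, $m$ is one of the end points, and $\Sigma=\Sigma(J)$. The
modes
\[
R=\{(\kp,-m):\kp\in S\}
\]
do not belong to $\Sigma$. They all have order $\nu=r-m$, so their
terms satisfy the same equation \eqref{ode}. The set $T=\Sigma\cup R$
contains all modes of order zero at $m$.

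\subsection{Boundedness of branches}

\begin{lem}\label{lem-bound}
Let $\mu$ be a $\Sigma$-branch on $J$ and let $\delta>0$. There is a
$C$ such that, for $r\in J$ sufficiently near $m$,
\begin{equation}\label{diffineq}
(\mathrm{sign}\,\nu)\,\mu'(r)\geq-C\bigl(1+\mu(r)\bigr)
\quad\text{whenever }\mu(r)>\tfrac14+\delta.
\end{equation}
Consequently $\mu(r)$ is bounded as $r\to m$.
\end{lem}

\begin{proof}
By continuity we may assume that $\mu$ meets no different function
$\mu_j$ at $r$. Take $f\in E_\Sigma(r,\mu(r))$ with $\|f\|=1$. Then
$\mu'(r)=(\partial_rQ_r)(f,f)$. If $f^T$ is the truncation of $f$, then
\[
Q_r(f,f)=Q_r(f^T,f^T)+\sum_{\iota\in R}\int_Y^\infty
\bigl(y^2|f_\iota'|^2+U|f_\iota|^2\bigr)\frac{dy}{y^2}.
\]
The left hand side equals $\mu$. Lemma~\ref{lem-green}~i) at $r_0=m$
and the inequality $U\geq\nu^2y^2-C$ give
\[
\|f^T\|_T^2+\sum_{\iota\in R}\int_Y^\infty
\nu^2y^2|f_\iota|^2\frac{dy}{y^2}\ll1+\mu,
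\]
uniformly for $r$ near $m$. We also have
$\partial_rU=\nu^{-1}y\partial_yU-2\pi k\nu y$. Therefore
\begin{equation}\label{hf}
\mu'(r)=\frac1\nu\sum_{\iota\in R}\int_Y^\infty
(y\partial_yU)\,|f_\iota|^2\frac{dy}{y^2}+O(1+\mu).
\end{equation}

Write $f_\iota(y)=y^{1/2}h(\tau)$ with $\tau=\log y$. Then
$h''=(U+\frac14-\mu)h$, so that
\[
\frac d{d\tau}\Bigl(|h'|^2+\bigl(\mu-\tfrac14-U\bigr)|h|^2\Bigr)
=-\frac{dU}{d\tau}\,|h|^2.
\]
The integral in \eqref{hf} is thus the value of
$|h'|^2+(\mu-\frac14-U)|h|^2$ at $y=Y$. Since $U(Y)\to0$ as $r\to m$,
this value is non-negative. This proves \eqref{diffineq}.

It follows that $e^{C|\nu|}(1+\mu)$ is a non-decreasing function of
$|\nu|$ wherever $\mu>\frac14+\delta$. So $\mu$ is bounded above near
$m$. It is bounded below by $-k^2r^2/4$.
\end{proof}

\subsection{An overdetermined problem}
For the rest of this section we assume:
\begin{equation}\label{hyp}
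\begin{gathered}
\text{$\Gm$ has unique nearest cusps, and}\\
\text{for each $\kp\in S$ the set $\Sigma$ contains a mode
$\iota_\kp$ at the cusp $\kp^*$.}
\end{gathered}
\end{equation}
Put
\[
\W'=\{f\in\W_T:a_\iota(f)=0\text{ for }\iota\in\Sigma\},\qquad
\W''=\{g\in\W_T:a_\iota(g)=0\text{ for }\iota\in R\}.
\]
The form $Q_r-\ld\langle\cdot,\cdot\rangle$ defines an operator
$P(r,\ld)$ from $\W'$ to the antidual of $\W''$. Both spaces have
finite codimension in $\W_T$. So by Lemma~\ref{lem-green}~i), $P$ is a
holomorphic family of Fredholm operators on $D\times\CC$, where $D$ is
a small disk around $m$.

By Lemma~\ref{lem-green}~ii), the kernel of $P(r,\ld)$ consists of the
truncations in $\W_T$ of the solutions whose terms in $\Sigma$ vanish.
No condition is imposed on the terms in $R$.

\begin{lem}\label{lem-inj}
The operator $P\bigl(m,s(1-s)\bigr)$ is injective for all large real
$s$.
\end{lem}

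\begin{proof}
The unitary character $e^{im\alpha}$ is trivial on every $\pi_\kp$.
So for $s>1$ there is an absolutely convergent Eisenstein series
$\mathrm{Ei}_\kp(s)$ of weight $km$ at each cusp.

Let $f$ be a solution whose truncation is in the kernel. Its only
possible terms of order zero are those in $R$, and they have the form
$c_\kp y^s+c_\kp'y^{1-s}$. Hence
$f-\sum_{\kp\in S}c_\kp\mathrm{Ei}_\kp(s)$ is square integrable, with
eigenvalue $s(1-s)$. For large $s$ this eigenvalue is below
$-k^2m^2/4$. So $f=\sum_{\kp\in S}c_\kp\mathrm{Ei}_\kp(s)$.

Let $\kp,\kp'\in S$. Since $\iota_{\kp'}\notin R$, the usual unfolding
shows that the term $\iota_{\kp'}$ of $\mathrm{Ei}_\kp(s)$ has the value
$D_{\kp\kp'}(s)\,I_{\kp'}(s)$ at $y=Y$. Here
\[
D_{\kp\kp'}(s)=\sum_\gamma u_\gamma|c_\gamma|^{-2s},\qquad
I_{\kp'}(s)=\int_\RR\Bigl(\frac Y{x^2+Y^2}\Bigr)^s
e^{-ikm\arg(x+iY)-2\pi i\nu'x}\,dx.
\]
The sum is over the double cosets in $g_\kp^{-1}\Gm g_{(\kp')^*}$ with
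lower left entry $c_\gamma\neq0$. The numbers $u_\gamma$ have absolute
value $1$ and do not depend on $s$, and $\nu'$ is the order of
$\iota_{\kp'}$ at $m$.

As $s\to\infty$ the integrand concentrates at $x=0$, so
$I_{\kp'}(s)\neq0$ for large $s$. Because $\Gm$ has unique nearest
cusps, the matrix $\bigl(c(\kp,\kp^*)^{2s}D_{\kp\kp'}(s)\bigr)$ tends
to a diagonal unitary matrix. The terms $\iota_{\kp'}$ of $f$ vanish,
so all $c_\kp$ are zero.
\end{proof}

\begin{lem}\label{lem-puis}
Let $\mu$ be a $\Sigma$-branch on $J$. There are an integer $e\geq1$
and a function $\sigma$ holomorphic near $0$ such that
\[
\mu(m\pm t^e)=\tfrac14-\sigma(t)^2\qquad\text{for small }t>0,
\]
where the sign is that of $\nu$ on $J$.
\end{lem}

\begin{proof}
The set $Z$ on which $P$ is not injective is an analytic subset of
$D\times\CC$. Indeed, a holomorphic Fredholm family reduces locally to
a finite holomorphic matrix, and $Z$ is defined by minors of this
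matrix. By Lemma~\ref{lem-inj}, $Z$ is a proper subset, hence nowhere
dense. It contains $(r,\mu(r))$ for $r\in J\cap D$.

By Lemma~\ref{lem-bound}, $\mu(r)$ has a limit point $\ld_*$ as
$r\to m$. Near $(m,\ld_*)$ the set $Z$ lies in the zero set of a
non-zero holomorphic function. Divide this function by the highest
possible power of $r-m$ and apply the Weierstrass preparation theorem.
We find an $\epsilon>0$ such that, for small $r-m\neq0$, the points of
$Z$ with $|\ld-\ld_*|\leq\epsilon$ lie on finitely many convergent
Puiseux series in $r-m$, all with constant term $\ld_*$. In particular
none of these points has $|\ld-\ld_*|=\epsilon$.

By continuity $\mu(r)$ stays in the disk $|\ld-\ld_*|<\epsilon$ for $r$
near $m$, and coincides with one of these series. Doubling $e$ if
necessary makes the square root of $\frac14-\mu$ holomorphic in $t$.
\end{proof}

\subsection{The degenerating Fourier terms}
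Families of holomorphic forms, such as $\eta^{24r}$, do pass through
the integers. They have to be excluded.

\begin{defn}
A real-analytic function of $r$ is \emph{admissible} if it is neither
a constant smaller than $1/4$ nor one of the functions
\[
\tfrac14-\bigl(j+\tfrac12\pm\tfrac12kr\bigr)^2,\qquad j=0,1,2,\dots.
\]
\end{defn}

Admissibility is preserved under analytic continuation. A function is
admissible if its value at $r=0$ is at least $1/4$. It is also
admissible if it is at least $1/4$ at two different points.

\begin{lem}\label{lem-trans}
In Lemma~\ref{lem-puis}, let $\mu$ be admissible, and take
$r=m\pm t^e$ and $\ld=\frac14-\sigma(t)^2$. For small $t>0$, the
decaying solution of \eqref{ode} with $\nu=r-m$ is proportional to
\[
\ph_0(t,y)+\xi(t)\,\ph_1(t,y),
\]
where the following hold.
\begin{enumerate}
\item[i)] The functions $\ph_0$ and $\ph_1$ are solutions of
\eqref{ode} that are meromorphic in $t$ near $0$. They are linearly
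independent for small $t\ne0$.
\item[ii)] The function $\xi$ is transcendental over the field of germs
of meromorphic functions at $t=0$.
\end{enumerate}
\end{lem}

\begin{proof}
We use \eqref{whit} with argument $z=4\pi t^ey$. Note that $p$ is a
non-constant polynomial in $t$. If $\sigma$ is constant, then it is
purely imaginary, by admissibility.

Suppose first that $\sigma\not\equiv0$. Then $\sigma$ is not a
rational constant. We have \cite[13.14.33]{DLMF}
\[
W_{p,\sigma}(z)=
\frac{\Gamma(2\sigma)}{\Gamma(\frac12+\sigma-p)}M_{p,-\sigma}(z)+
\frac{\Gamma(-2\sigma)}{\Gamma(\frac12-\sigma-p)}M_{p,\sigma}(z).
\]
The function $z^{-1/2\mp\sigma}M_{p,\pm\sigma}(z)$ is entire in $z$,
meromorphic in the parameters, and equal to $1$ at $z=0$. Both
coefficients are meromorphic in $t$. If one of them vanished
identically, then $\frac12\pm\sigma-p$ would be a constant $-j$ with
$j\in\{0,1,\dots\}$, which admissibility excludes. Dividing by
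$t^{e(1/2-\sigma)}$ we obtain i), with $\xi(t)=t^{2e\sigma(t)}$.

If $\sigma\equiv0$ we use instead \cite[13.14.3 and 13.2.9]{DLMF}
\[
W_{p,0}(z)=-\frac{z^{1/2}e^{-z/2}}{\Gamma(\frac12-p)}
\sum_{n\geq0}\frac{(\frac12-p)_n}{(n!)^2}z^n
\Bigl(\log z+\frac{\Gamma'}\Gamma\bigl(\tfrac12-p+n\bigr)
-2\frac{\Gamma'}\Gamma(1+n)\Bigr).
\]
This gives i) with $\xi(t)=\log t$. The two solutions are independent
because $\ph_0$ contains $\log y$ and $\ph_1$ does not.

A polynomial relation for $\xi$ with meromorphic coefficients persists
under analytic continuation around $t=0$. The determinations of $\xi$
are $\xi(t)e^{4\pi ien\sigma(t)}$ in the first case and
$\xi(t)+2\pi in$ in the second, with $n\in\ZZ$. For all but countably
many $t$ they are pairwise distinct. So the polynomial is zero, which
proves ii).
\end{proof}

\begin{prop}\label{prop-pass}
Assume \eqref{hyp}. Every admissible $\Sigma$-branch $\mu$ on $J$ is a
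$(\Sigma\cup R)$-branch on a subinterval of $J$ adjacent to $m$.
\end{prop}

\begin{proof}
Restrict $P$ to the curve $t\mapsto\bigl(m\pm t^e,\frac14-\sigma(t)^2\bigr)$.
This gives a holomorphic Fredholm family in one variable. So there are
holomorphic vectors $f^1(t),\dots,f^M(t)$ that form a basis of its
kernel for small $t\ne0$. Since $\mu$ is a branch, $M\geq1$. The
matrices
\[
\mathbf a(t)=\bigl(a_\iota(f^j(t))\bigr),\qquad
\mathbf b(t)=\bigl(b_\iota(f^j(t))\bigr),\qquad
\iota\in R,\quad 1\leq j\leq M,
\]
are holomorphic, by \eqref{green}.

For small $t>0$ the kernel contains the truncation of a non-zero
element of $E_\Sigma(r,\mu(r))$. All its terms in $R$ are multiples of
the one decaying solution in Lemma~\ref{lem-trans}. Thus the matrix
\begin{equation}\label{pencil}
(\ph_0+\Xi\ph_1)(t,Y)\;\mathbf b(t)
-\partial_y(\ph_0+\Xi\ph_1)(t,Y)\;\mathbf a(t)
\end{equation}
has rank less than $M$ when $\Xi=\xi(t)$. Its minors of size $M$, if
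there are any, are polynomials in $\Xi$ with meromorphic coefficients.
By Lemma~\ref{lem-trans}~ii) they vanish identically. So
\eqref{pencil} has rank less than $M$ for \emph{all} $\Xi\in\CC$.

Fix a small $t>0$. Since $\ph_0$ and $\ph_1$ are linearly independent,
the ratio of the two scalar coefficients in \eqref{pencil} takes all
values in $\mathbb P^1(\CC)$ but one. By continuity, every linear
combination of $\mathbf a(t)$ and $\mathbf b(t)$ has rank less than
$M$. In particular this holds for $\mathbf b(t)-i\,\mathbf a(t)$.

Hence there is a non-zero $f\in\ker P(r,\mu(r))$ with
$b_\iota(f)=i\,a_\iota(f)$ for all $\iota\in R$. Formula \eqref{green}
gives
\[
Q_r(f,f)-\mu(r)\|f\|^2=i\sum_{\iota\in R}|a_\iota(f)|^2.
\]
The left hand side is real. So $a_\iota(f)=b_\iota(f)=0$ for
$\iota\in R$, and these terms of the solution vanish identically. Thus
$f$ is a non-zero element of $E_{\Sigma\cup R}(r,\mu(r))$.
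\end{proof}

\section{Proofs of Theorems \ref{thm-pert}, \ref{thm-curves} and
\ref{thm-open}}\label{sect-proofs}

All three theorems rest on the following consequence of
Proposition~\ref{prop-pass}.

\begin{prop}\label{prop-none}
Let $J$ be a bounded open interval with integral end points, and let
$\Sigma(J)$ satisfy \eqref{hyp}. Then there is no admissible
$\Sigma(J)$-branch on $J$.
\end{prop}

\begin{proof}
Suppose that $\mu$ is such a branch. Let $J'$ be the open interval
obtained by moving one end point $m$ of $J$ outwards by $1$. Then
$\Sigma(J')=\Sigma(J)\cup R$. By Proposition~\ref{prop-pass}, $\mu$ is
a $\Sigma(J')$-branch on a subinterval of $J$. By Lemma~\ref{lem-cont}
this branch extends to $J'$, and the extension agrees with $\mu$ on $J$
by analyticity. It is admissible, and $\Sigma(J')$ satisfies
\eqref{hyp}.

Repeating this at both ends, we continue $\mu$ to all of $\RR$. It is a
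$\Sigma(J_n)$-branch on $J_n=(-n,n)$ for all large $n$. Fix $r\in J$.
The spaces $E_{\Sigma(J_n)}(r,\mu(r))$ are non-zero, have finite
dimension, and decrease with $n$. So they have a common non-zero
element $f$. Every mode at a cusp in $S$ belongs to some $\Sigma(J_n)$.
Hence $f$ vanishes near such a cusp, and therefore everywhere. This is
a contradiction.
\end{proof}

\subsection{Cuspidal perturbations}

\begin{proof}[Proof of Theorem~\ref{thm-pert}]
Take $J=(-1,1)$. Then $\Sigma=\Sigma(J)$ consists of the modes
$(\kp,0)$ with $\kp\in\C$, and \eqref{hyp} holds. Consider the finitely
many pairs $(\mu_i,\psi_i)$ in the proof of Lemma~\ref{lem-cont} for
which $\mu_i(0)=\ld_0$. These $\mu_i$ are admissible. By
Proposition~\ref{prop-none} none of them is a $\Sigma$-branch. So each
matrix $B_{\mu_i}$ in \eqref{Bmu} has a minor, of size equal to its
number of columns, that is not identically zero.

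Choose $d$ such that these minors, and the non-zero differences
$\mu_i-\mu_j$, vanish to order at most $d$ at $r=0$. We show that a
cuspidal perturbation of length $\ell$ of some $F_0\ne0$ can exist only
if $\ell<2d$.

Let $f(r)=\sum_{j\leq\ell}f_jr^j$ be the Taylor polynomial of
$e^{-ir\theta}\sum F_jr^j$, and put $\ld(r)=\sum\ld_jr^j$. The $f_j$
are rapidly decreasing functions on $X$, and
$(H_r-\ld(r))f(r)\equiv0$ modulo $r^{\ell+1}$. By induction on $j$ and
interior elliptic estimates, their derivatives decrease rapidly as
well. Again by induction, the term $(\kp,0)$ of $f_j$ is a rapidly
decreasing solution of $-y^2\ph''=\ld_0\ph$, so it is zero. Hence
$f(r)\in\W_\Sigma^0$ and
\begin{equation}\label{approx}
Q_r(f(r),g)-\ld(r)\langle f(r),g\rangle
=O\bigl(|r|^{\ell+1}\|g\|_\Sigma\bigr)\qquad(g\in\W_\Sigma).
\end{equation}

Let $r$ be real and small, and put
$c_i(r)=\langle f(r),\psi_i(r)\rangle$. On the orthogonal complement of
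the $\psi_i(r)$ in $\W_\Sigma^0$, taken with respect to
$\langle\cdot,\cdot\rangle$, the form in \eqref{approx} has a uniformly
bounded inverse. So \eqref{approx} gives
\[
\Bigl\|f(r)-\sum_ic_i(r)\psi_i(r)\Bigr\|_\Sigma=O(|r|^{\ell+1}),\qquad
\bigl(\mu_i(r)-\ld(r)\bigr)c_i(r)=O(|r|^{\ell+1}).
\]
Applying \eqref{approx} and \eqref{green} to fixed functions $g$ with
arbitrary values $a_\iota(g)$, we obtain in addition
\[
\sum_ic_i(r)\,b_\iota(\psi_i(r))=O(|r|^{\ell+1})\qquad(\iota\in\Sigma).
\]

Since $F_0\ne0$, there is an $i_0$ with $c_{i_0}(0)\ne0$. Put
$\mu=\mu_{i_0}$. Then $\ld(r)=\mu(r)+O(|r|^{\ell+1})$. Suppose that
$\ell\geq2d$. It follows that $c_i(r)=O(|r|^{\ell+1-d})$ whenever
$\mu_i\not\equiv\mu$. So $B_\mu(r)$, applied to the vector of the
remaining $c_i(r)$, is $O(|r|^{\ell+1-d})$. By Cramer's rule
$c_{i_0}(r)=O(|r|^{\ell+1-2d})$. This contradicts $c_{i_0}(0)\ne0$.
\end{proof}

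\begin{proof}[Proof of Corollary~\ref{cor-fin}]
The group $\tGm$ acts by left translation on the space $V$ in question.
Each element of $V$ lies in a submodule of finite dimension on which
the action is unipotent. Write the action of $\zeta$ as $e^{i\pi kN}$
with $N$ locally nilpotent. A unipotent operator has a unique unipotent
$v$-th root, so $\varepsilon_j$ acts as $e^{i\pi kN/v_j}$. The genus is
zero and there is one cusp. So \eqref{rel} shows that every
$\gamma\in\tGm$ acts as $e^{i\alpha(\gamma)N}$.

The elements of $V$ are polynomials in $\vt$, so $\zeta$ also acts as
$e^{\pi\partial_\vt}$. Taking logarithms gives $\partial_\vt=ikN$ on
$V$. The kernel of $N$ is the space of cusp forms of weight zero and
eigenvalue $\ld$, which has finite dimension.

Suppose that $N^\ell F\neq0$ and $N^{\ell+1}F=0$, and put
$F_j=N^{\ell-j}F$. Then $N$ acts on $\sum F_jr^j$ as multiplication by
$r$, modulo $r^{\ell+1}$. So the $F_j$ form a cuspidal perturbation of
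length $\ell$ of $F_0\ne0$. By Theorem~\ref{thm-pert}, $\ell$ is
bounded. Thus $N$ is nilpotent on $V$, with kernel of finite dimension.
\end{proof}

\subsection{Eigenvalue curves}

\begin{proof}[Proof of Theorem~\ref{thm-curves}]
Take $J=(-1,1)$, so that $\Sigma=\Sigma(J)$ consists of one mode. We
claim that $E_\Sigma(r,\ld)\ne0$ for only finitely many
$(r,\ld)\in[0,\frac12]\times[\frac14,\Lambda]$. Otherwise, by
Lemma~\ref{lem-cont}, infinitely many such points lie on the graph of
one $\mu_i$. This function is then an admissible $\Sigma$-branch,
contrary to Proposition~\ref{prop-none}.

For $0<r<1$ the decaying solutions of \eqref{ode} form a line. So an
eigenspace of dimension at least two contains a non-zero element of
$E_\Sigma(r,\ld)$. This proves i).

An eigenvalue curve $\mu$ is a branch on $(0,1)$ for the empty set of
modes. By Lemma~\ref{lem-bound} it is bounded near $0$. Suppose that
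$\mu(r_n)\geq\frac14+3\delta$ for some $\delta>0$ and a sequence
$r_n\downarrow0$. By \eqref{diffineq} there is an $r_*>0$, independent
of $n$, such that $\mu>\frac14+2\delta$ on $[r_n,r_*]$. Hence
$\mu>\frac14+2\delta$ on $(0,r_*]$. By i), $\mu(r)$ is a simple
eigenvalue for all small $r$. By continuity it is the $j$-th eigenvalue
in increasing order, with $j$ independent of $r$.

Now take test functions $y^{1/2}h(\log y)$ supported in
$Y<y<r^{-1/2}$. There $U=O(r)$ for the mode of order $r$. The min-max
principle shows that the $j$-th eigenvalue is at most
$\frac14+O\bigl(j^2/(\log r)^2\bigr)$. This contradiction proves ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-open}]
Suppose that there are uncountably many exceptional $r$. Then
uncountably many of them lie in one interval $J=(m,m+1)$ with
$m\in\ZZ$. The set $\Sigma=\Sigma(J)$ consists of the modes $(\kp,0)$
with $\kp\notin S$, so \eqref{hyp} holds. For $\ld\geq1/4$ no non-zero
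solution of $-y^2\ph''=\ld\ph$ is square integrable at $\infty$ with
respect to $dy/y^2$. Hence the exceptional forms lie in
$E_\Sigma(r,\ld)$.

By Lemma~\ref{lem-cont} there is a $\mu_i$ such that
$\mu_i(r)\geq1/4$ and $E_\Sigma(r,\mu_i(r))\neq0$ for uncountably many
$r\in J$. It is an admissible $\Sigma$-branch, contrary to
Proposition~\ref{prop-none}.
\end{proof}

\end{document}
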